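# Hydrodynamic limit and gradient flow for Brownian hard-core particles in three and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Brownian particles in $\mathbb R^d$, $d\ge3$, with an impenetrable spherical core and a short-range repulsion that diverges like $g^{-\alpha}$ as the gap $g$ between two cores closes. We assume $\alpha>d-3$, so that in three dimensions every $\alpha>0$ is allowed. At fixed volume fraction we prove that the empirical measure converges to the unique solution of a nonlinear diffusion equation driven by the thermodynamic pressure. The result covers all densities below close packing and all initial laws with relative entropy of order $N$. It needs no mixing condition and allows phase transitions. We also prove a large-deviation upper bound on path space, which is sharp along smoothly driven evolutions. Its rate function is the energy-dissipation functional of the Wasserstein metric, so excluded volume changes the free energy but not the dissipation. Both main steps use optimal transport, first to rule out concentration of stress on force chains and then to unjam dense packings.

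## 1. Introduction

### 1.1. Continuum modelling of particles of finite size

Colloids, proteins and ions in solution diffuse but cannot overlap. Continuum models for them are commonly assembled from a free energy and a dissipation mechanism. Gavish, Nyquist and Peletier [GNP] derived both from the large deviations of Brownian hard rods on a line. They found that the length of the rods enters the free energy, while the dissipation remains the Wasserstein metric of point particles.

Their proof uses a change of variables that exists only in one dimension. They asked which equation and which gradient structure describe finite-size particles in general. In higher dimensions they expected a metric different from the Wasserstein metric, because spheres have to move around each other. We answer this question for one species of particles with a hard core and a contact repulsion, in dimension $d\ge3$.

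### 1.2. Earlier work

The form of the limit equation has long been predicted; see [Sp], the low-density expansion [BC], and the recent physical derivation [SJ+]. In one dimension it was proved by Rost [Ro] for hard rods and by Varadhan [V] for smooth repulsive potentials. In higher dimensions the closest result is due to Uchiyama [U], who proved a virial theorem and obtained the equation conditionally on an a priori moment bound; see also the review [FLR]. For lattice particles with extended cores the limit is proved in one dimension and open in two [BB+].

A hard core creates two obstacles. First, packings can be jammed [TS]. The configuration space of a box is then disconnected, and a locally stationary state need not be a Gibbs state. Second, the entropy does not control the forces. A thin network of force chains costs almost no free energy, and could carry a finite part of the stress.

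### 1.3. The model: hard cores with a contact repulsion

**Assumption 1.1.** The dimension is $d\ge3$.

- **(U)** The pair potential $u$ equals $+\infty$ on $[0,1]$. On $(1,\infty)$ it is $C^2$, non-increasing, and zero for large arguments. For some $\alpha>d-3$,
$$-u'(1+g)\asymp g^{-\alpha-1},\qquad u''(1+g)=O(g^{-\alpha-2})\qquad\text{as }g\downarrow0 .$$
- **(V)** The potential $V\in C^2(\mathbb R^d)$ has bounded first and second derivatives, and $V(y)\ge c|y|-C$ with $c>0$.

The repulsive layer may be arbitrarily thin. Put $H(x)=\sum_{i<j}u(|x_i-x_j|)$ and $L=N^{1/d}$. We consider $N$ particles with cores of diameter $1/L$, moving according to
$$dY_i=-\nabla V(Y_i)\,dt-\tfrac12\nabla_{Y_i}\big[H(LY)\big]\,dt+dB_i. \tag{1.1}$$
This process exists globally (Appendix A) and is reversible with respect to
$$\pi_N(dy)\propto\exp\Big(-H(Ly)-2\sum_iV(y_i)\Big)dy .$$
We write $\mathbb P_N$ for its stationary law. The empirical measure $\rho_N(t)=\frac1N\sum_i\delta_{Y_i(t)}$ is a random element of $\mathcal C=C([0,T];\mathcal P(\mathbb R^d))$, where $\mathcal P(\mathbb R^d)$ carries the narrow topology.

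Let $\rho_c$ be the maximal number density of packings of balls of diameter one. Let $f$ be the free energy density of the potential $u$, and let $P(r)=rf'(r)-f(r)$ be the pressure (Section 2.1). The function $P$ is continuous and non-decreasing, with $P(0)=0$ and $P(\rho_c)=\infty$. It is constant on any interval of phase coexistence. The macroscopic free energy is
$$\mathcal F(\rho)=\int\Big[\tfrac12f(\rho)+V\rho\Big]dy+c_{\mathcal F},$$
normalized by $\min\mathcal F=0$, and equal to $+\infty$ unless $\rho$ has a density bounded by $\rho_c$.

### 1.4. Main result I: the continuum limit

We allow an external field and a mean-field Coulomb interaction. Let $b(t,y)$ be bounded, continuous, and uniformly Lipschitz in $y$. Let $\beta\in\mathbb R$, and let $G$ be the Newtonian kernel, $-\Delta G=\delta_0$. We add to (1.1) the drift
$$b(t,Y_i)-\frac\beta N\sum_{j\ne i}\nabla G(Y_i-Y_j), \tag{1.2}$$
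which is bounded uniformly in $N$ because of the hard core. The limit equation is
$$\partial_t\rho=\tfrac12\Delta P(\rho)+\operatorname{div}\big[\rho\,(\nabla V+\beta\nabla G*\rho-b)\big]. \tag{1.3}$$

**Definition 1.2.** A path $\rho\in\mathcal C$ is *admissible* if $\rho_t\le\rho_c$ for all $t$ and $P(\rho)\in L^1((0,T)\times\mathbb R^d)$. A *solution* of (1.3) is an admissible path that satisfies (1.3) in the sense of distributions.

**Theorem 1.3 (Hydrodynamic limit).** *Let Assumption 1.1 hold, and let the particles follow (1.1) with the additional drift (1.2). Suppose that the initial laws $\nu_N$ have relative entropy $\mathcal H(\nu_N|\pi_N)\le CN$, and that $\rho_N(0)\to\rho^\circ$ in probability. Then $\rho_N$ converges in probability in $\mathcal C$ to the unique solution of (1.3) with initial datum $\rho^\circ$. Such initial laws exist whenever $\mathcal F(\rho^\circ)<\infty$.*

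The initial state need not be close to local equilibrium. It may, for instance, be a dense amorphous packing whose points are slightly smeared and randomly labelled. For $\beta\neq0$, equation (1.3) is a one-species Poisson–Nernst–Planck equation with steric effects.

### 1.5. Main result II: large deviations of the evolutions

For an admissible path define
$$\int_0^T|\dot\rho|^2dt=\inf\Big\{\iint|v|^2\rho:\ \partial_t\rho+\operatorname{div}(\rho v)=0\Big\},\qquad 
|\partial\mathcal F|^2(\rho)=\int\frac{|\frac12\nabla P(\rho)+\rho\nabla V|^2}{\rho}.$$
The second expression is $+\infty$ unless $P(\rho)\in W^{1,1}_{\rm loc}$. It is the squared norm of the formal Wasserstein gradient of $\mathcal F$. For paths with finite second moments, $|\dot\rho|$ is the Wasserstein metric derivative [AGS, Th. 8.3.1]. Set
$$I(\rho)=\mathcal F(\rho_0)+\mathcal F(\rho_T)+\frac12\int_0^T\Big[|\dot\rho|^2+|\partial\mathcal F|^2(\rho_t)\Big]dt, \tag{1.4}$$
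and $I=+\infty$ on paths that are not admissible. This has the form of the rate function of [GNP] for a stationary start.

**Theorem 1.4 (Large deviations on path space).** *Let Assumption 1.1 hold.*

1. *For every closed $\mathcal A\subset\mathcal C$, $\ \limsup_N\frac1N\log\mathbb P_N(\rho_N\in\mathcal A)\le-\inf_{\mathcal A}I$.*
2. *Let $\rho$ solve (1.3) with $\mathcal F(\rho_0)<\infty$, $\beta=0$, and $b=\nabla\varphi$ for some $\varphi\in C_c^\infty([0,T]\times\mathbb R^d)$. Then $I(\rho)=2\mathcal F(\rho_0)+\frac12\iint|b|^2\rho$, and for every open $O\ni\rho$,*
$$\liminf_N\tfrac1N\log\mathbb P_N(\rho_N\in O)\ge-I(\rho).$$

### 1.6. Consequences: the limit equation as a Wasserstein gradient flow

**Corollary 1.5.** *Let $b=0$, $\beta=0$ and $\mathcal F(\rho^\circ)<\infty$. The limit in Theorem 1.3 is the only admissible path starting at $\rho^\circ$ that satisfies*
$$\mathcal F(\rho_T)-\mathcal F(\rho_0)+\frac12\int_0^T\Big[|\dot\rho|^2+|\partial\mathcal F|^2(\rho_t)\Big]dt=0 .$$

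### 1.7. Ingredients of the proofs

The framework is the entropy method [GPV, V], in which one has to replace the microscopic stress by $P(\rho)\,\mathrm{Id}$. Phase transitions were first treated in this framework by Rezakhanlou [Re]. There are two new ingredients.

The first is a higher-integrability estimate for the forces (Theorem 3.1). A strongly compressed particle either buckles sideways, which costs Fisher information, or is braced by forces in all directions. We bound the number of braced particles by integrating by parts against an optimal-transport vector field with random weights. This step is modelled on Serre's compensated integrability for positive divergence-free tensors, and on his version for tensors carried by graphs [S1, S2].

The second is a geometric unjamming theorem (Theorem 4.1). If small gaps are rare in a moment sense, every local rearrangement of an infinite packing can be carried out by a continuous motion. The motion is built from monotone maps, each of which doubles the smallest gap.

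The symmetric form (1.4) then comes from time reversal, as in [MPR].

### 1.8. Conclusion and discussion

The geometric objection of [GNP] applies to our particles, since they cannot overlap. Nevertheless Theorem 1.4 shows that the dissipation is the Wasserstein metric. The reason is that pair forces cancel in the motion of a local centre of mass, so the mobility of a single species is $\rho$ at every density. This gives no information about mixtures.

Two things are not proved here. The lower bound is established only for smoothly driven paths. Also, purely reflecting hard spheres are not covered. They correspond formally to $\alpha=0$, and in three dimensions this is exactly the value at which the exponent $q$ of Theorem 3.1 equals one.

### 1.9. Overview and notation

Section 2 collects preliminaries. Sections 3 and 4 contain the two new ingredients. Sections 5 and 6 identify the stress, and Section 7 proves the main results.

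In Sections 2–6 we use the microscopic positions $x_i=LY_i$, so that cores have diameter one. We write $B_R$ for the ball of radius $R$ about the origin, and $\varphi_L=\varphi(\cdot/L)$. We fix a smooth radial probability density $\vartheta$ supported in $B_1$ and put $\vartheta_\ell=\ell^{-d}\vartheta(\cdot/\ell)$. For a measure, a subscript $\ell$ denotes convolution with $\vartheta_\ell$.

## 2. Preliminaries

### 2.1. Thermodynamics

Let $Z(\Lambda,n)=\frac1{n!}\int_{\Lambda^n}e^{-H}dx$. We use the following classical facts [Ru, §3.4]. If $\Lambda$ runs through growing dilates of a parallelepiped and $n/|\Lambda|\to r\in[0,\rho_c)$, then
$$-|\Lambda|^{-1}\log Z(\Lambda,n)\to f(r).$$
The limit is convex and continuous on $[0,\rho_c)$, with $f(0)=0$. We extend it to a lower semicontinuous function that is $+\infty$ outside $[0,\rho_c]$. Its Legendre transform is
$$f^*(\mu)=\lim|\Lambda|^{-1}\log\sum_ne^{\mu n}Z(\Lambda,n).$$
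Since $u\ge0$, every term of this limit is at most $e^\mu$, and $f(r)\ge r\log r-r$.

By Ginibre's inequality [Gi], the grand-canonical variance of $n$ is at least its mean divided by $1+e^\mu\int(1-e^{-u(|x|)})dx$. Hence $f^*$ is strictly convex, $f\in C^1(0,\rho_c)$, $f'(0+)=-\infty$, and $P=f^*\circ f'$.

If the points of a packing that have a gap smaller than $\eta$ have density $\theta$, then the total density is at most
$$\rho_c(1+\eta)^{-d}+\theta. \tag{2.1}$$
The grand-canonical pair correlation is at most $e^{2\mu-u}$, so that $\theta=o(\eta)$ at any finite $\mu$. By (2.1) the density is then strictly below $\rho_c$. Therefore $f'(r)$ and $P(r)$ tend to infinity as $r\uparrow\rho_c$.

**Lemma 2.1.** *Under $\pi_N$ the empirical measures satisfy a large-deviation principle with good rate function $2\mathcal F$. Moreover $\int e^{\sum_iV(y_i)}d\pi_N\le e^{CN}$.*

*Proof.* Let $m_N$ be the image of $\frac1{N!}e^{-H(x)-2\sum V(x_i/L)}dx$ under the macroscopic empirical measure, and let $\mathcal G(\rho)=\int[f(\rho)+2V\rho]$. Cut space into large cubes of fixed microscopic size and drop the interaction between different cubes. For $\varphi\in C_b$, and also for $\varphi=V$, this gives
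$$\limsup_N\tfrac1N\log\int e^{N\langle\rho,\varphi\rangle}dm_N\le\int f^*(\varphi-2V)\,dy<\infty .$$
The choice $\varphi=V$ gives exponential tightness. Chebyshev's inequality and convex duality give the upper bound with rate $\mathcal G$.

For the lower bound, first let $\rho$ be constant and less than $\rho_c$ on each of finitely many cubes, and zero elsewhere. Subdivide the cubes finely. Place the prescribed number of particles in each, keeping them away from the faces by the range of $u$. The definition of $f$ then gives the lower bound $-\mathcal G(\rho)$.

Any $\rho$ with $\mathcal G(\rho)<\infty$ is a limit of such densities along which $\limsup\mathcal G\le\mathcal G(\rho)$. To see this, restrict $\rho$ to a large ball, multiply by $\theta<1$, dilate to restore unit mass, and average over small cubes. Then use $f(\theta r)\le\theta f(r)$ and Jensen's inequality. Normalizing $m_N$ completes the proof. ∎

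### 2.2. Stress and Fisher information

On $\Omega=\{x\in\mathbb R^{dN}:|x_i-x_j|>1\text{ for }i\ne j\}$ put
$$r_{ij}=|x_i-x_j|,\qquad g_{ij}=r_{ij}-1,\qquad e_{ij}=\frac{x_i-x_j}{r_{ij}},\qquad F_{ij}=-u'(r_{ij})\ge0 .$$
Each particle interacts with a bounded number of others. Let $\mathcal U_{ij}$ be the uniform probability measure on the segment $[x_i,x_j]$. The density, stress and pressure measures are
$$\mathsf n=\sum_i\delta_{x_i},\qquad\sigma=\mathsf n\,\mathrm{Id}+\sum_{i<j}F_{ij}r_{ij}\,e_{ij}\otimes e_{ij}\,\mathcal U_{ij},\qquad\mathsf p=\tfrac1d\operatorname{tr}\sigma .$$
For every smooth vector field $\xi$ on $\mathbb R^d$,
$$\sum_i\big[\operatorname{div}\xi(x_i)-\xi(x_i)\cdot\nabla_iH\big]=\int\nabla\xi:d\sigma. \tag{2.2}$$

We call a probability measure *regular* if it has the form $\nu=\psi^2e^{-H}dx$ with $\psi\in C^1_c(\Omega)$. For such $\nu$ we put
$$s=\nabla\log\psi^2,\qquad D(\nu)=\frac{L^2}N\,E_\nu|s|^2 .$$
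Integration by parts gives
$$E_\nu[X\cdot\nabla H-\operatorname{div}X]=E_\nu[X\cdot s]. \tag{2.3}$$
Here $X=(X_i)$ is any measurable field such that $X_i$ is Lipschitz in the variable $x_i$, with $X_i$ and its Lipschitz constant locally bounded on $\Omega$.

### 2.3. Laguerre cells

We use the following form of semi-discrete optimal transport [AHA].

**Lemma 2.2.** *Let $x_1,\dots,x_n$ be distinct, let $w_i>0$, and let $B$ be the closed ball about the origin of volume $\sum w_i$. Among the partitions of $B$ with $|C_i|=w_i$, an essentially unique one maximizes $\sum_i\int_{C_i}x_i\cdot p\,dp$. Its cells are convex. There is a convex $\phi:\mathbb R^d\to\mathbb R$, all of whose subgradients lie in $B$, such that $C_i\subset\partial\phi(x_i)$. In particular,*
$$(p-p')\cdot(x_i-x_j)\ge0\qquad\text{for }p\in C_i,\ p'\in C_j. \tag{2.4}$$

## 3. Higher integrability of the forces

Put
$$\gamma=\frac{\alpha+1}{\alpha+2},\qquad q=\gamma+\frac1{d-1}.$$
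The condition $\alpha>d-3$ says exactly that $q>1$. For a small $g_0>0$, fixed below, define
$$g_i=\min\big(g_0,\min_{j\neq i}g_{ij}\big),\qquad\Phi_i=g_i^{-\alpha-1},\qquad a_i=\min(\Phi_i^{q-1},L^2),\qquad\Theta_i=a_i\Phi_i .$$
These functions are locally Lipschitz on $\Omega$, and $F_{ij}\le C\Phi_i$ for all $j$.

**Theorem 3.1.** *Every regular $\nu$ satisfies $E_\nu\sum_i\Theta_i\le CN(1+D(\nu))$, with $C$ depending only on $d$ and $u$.*

We will choose a small $\varepsilon>0$, and then $g_0$ so small that $g_0^\alpha\le\varepsilon^2$, that $\varepsilon g_0^{-\alpha-1}$ is large, and that
$$F_{ij}\ge c\,g_{ij}^{-\alpha-1}\ge 8q(\alpha+1)/g_{ij}\qquad\text{whenever }g_{ij}<g_0. \tag{3.1}$$
In this section, constants without a subscript do not depend on $\varepsilon$ or $g_0$. Define the stiffness matrix and a threshold by
$$K_i=\sum_{j\ne i}\kappa(g_{ij})\,e_{ij}\otimes e_{ij},\qquad\kappa(g)=(g^{-\alpha-2}-1)_+,\qquad\lambda_i=\varepsilon\Phi_i\ge1 .$$
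A particle with $g_i<g_0$ is called *braced* if $K_i\ge\lambda_i\mathrm{Id}$, and *loose* otherwise.

### 3.1. Loose particles buckle

**Lemma 3.2.** $E_\nu[\Theta_i\mathbf 1_{\{i\text{ loose}\}}]\le CL^2E_\nu|s_i|^2+C\varepsilon E_\nu\Theta_i$.

*Proof.* All derivatives are taken in $x_i$. We drop the index $i$, except in $g_i$ and $s_i$. Let $Q=\lambda(\lambda+K)^{-1}$, which is a smoothed projection onto the soft directions, and let $A=aQ$. Apply (2.3) to the field that equals $A\nabla H$ on particle $i$ and zero on the others. Completing the square gives
$$E_\nu\big[-\operatorname{tr}(A\nabla^2H)\big]\le\tfrac12E_\nu[s_i\cdot As_i]+\tfrac12E_\nu\big|A^{-1/2}\operatorname{div}A\big|^2. \tag{3.2}$$
Since $K\ge\kappa(g_j)\,e_j\otimes e_j$ and $\lambda\ge1$,
$$|Q^{1/2}e_j|^2\le\frac{\lambda}{\lambda+\kappa(g_j)}\le\lambda g_j^{\alpha+2}. \tag{3.3}$$

The Hessian is $\nabla^2H=\sum_j\big[(u''(r_j)+F_j/r_j)\,e_j\otimes e_j-(F_j/r_j)\,\mathrm{Id}\big]$. By (3.3) and (U),
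$$-\operatorname{tr}(Q\nabla^2H)\ge\operatorname{tr}Q\sum_j\frac{F_j}{r_j}-C\lambda\ge c\,\Phi\,\mathbf 1_{\{\text{loose}\}}-C\lambda ,$$
because $\operatorname{tr}Q\ge\frac12$ for a loose particle.

Next, let $(\mathbf e_k)$ be the standard basis. Then
$$a^{-1/2}A^{-1/2}\operatorname{div}A=Q^{1/2}\nabla\log a+(\mathrm{Id}-Q)Q^{1/2}\nabla\log\lambda-\lambda^{-1}\sum_kQ^{1/2}(\partial_kK)Q\mathbf e_k .$$
The gradients of $\log a$ and $\log\lambda$ have size at most $C/g_i$ and are parallel to the direction of the nearest neighbour. By (3.3) the first two terms are at most $C\lambda^{1/2}$.

In the last term only neighbours with $g_j<1$ occur. Differentiating $\kappa(g_j)$ contributes at most
$$\lambda^{-1}|\kappa'(g_j)|\,|Q^{1/2}e_j|^3\le C\lambda^{1/2}.$$
Differentiating $e_j$ contributes at most
$$C\lambda^{-1}\kappa(g_j)|Q^{1/2}e_j|\le C(\lambda g_i^{\alpha+2})^{-1/2}=C(\varepsilon g_i)^{-1/2}\le C\lambda^{1/2},$$
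where we used $g_i^\alpha\le\varepsilon^2$. Thus $|A^{-1/2}\operatorname{div}A|^2\le Ca\lambda=C\varepsilon\Theta$. Insert these bounds and $A\le L^2\,\mathrm{Id}$ into (3.2). ∎

### 3.2. Braced particles are rare

Write $\bar\Theta=N^{-1}E_\nu\sum_i\Theta_i$, which is finite for regular $\nu$.

**Lemma 3.3.** $N^{-1}E_\nu\sum_i\Theta_i\mathbf 1_{\{i\text{ braced}\}}\le C_\varepsilon\,\bar\Theta^{1/d}D(\nu)^{1/2}$.

*Proof.* *Step 1: a monotone vector field.* Fix weights $w_i>0$ and apply Lemma 2.2. Let $\tau$ be the radius of $B$ and $X_i$ the centroid of $C_i$. The maximal value $\Psi(x)$ in Lemma 2.2 is a supremum of linear functions of $x$, so it is convex, and $\nabla_i\Psi=w_iX_i$ almost everywhere. Therefore
$$\int X\cdot\nabla h\,dx=-\sum_iw_i^{-1}\langle\Delta_i\Psi,h\rangle\le0 \tag{3.4}$$
for every non-negative Lipschitz $h$ with compact support.

The distance from the centroid of a convex body to a supporting hyperplane is at least $1/(d+1)$ times the width in the normal direction. Writing $\operatorname{wd}(C,e)$ for the width of $C$ in direction $e$, we obtain from (2.4)
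$$X\cdot\nabla g_{ij}=(X_i-X_j)\cdot e_{ij}\ge\frac{\operatorname{wd}(C_i,e_{ij})}{d+1}\ge0. \tag{3.5}$$

*Step 2: random weights.* We want $w_i$ to be comparable to $\Theta_i(x)$, without having to differentiate the cells with respect to the weights. Let $w_i=\Theta_i(x)e^{\xi_i}$, where the $\xi_i$ are independent of each other and of $x$, with density $e^{-2|\xi|}$. The joint density of $(x,\log w)$ is
$$h=\psi^2e^{-H}\prod_i\exp\big(-2|\log w_i-\log\Theta_i(x)|\big).$$
Apply (3.4) for fixed $w$, and then integrate over $w$. Almost everywhere,
$$X\cdot\nabla\log h\ \ge\ X\cdot s+\sum_{i<j}F_{ij}\,X\cdot\nabla g_{ij}-2\sum_i|X\cdot\nabla\log\Theta_i| .$$
If $g_i<g_0$ and $j$ is the nearest neighbour of $i$, then $|X\cdot\nabla\log\Theta_i|\le q(\alpha+1)g_{ij}^{-1}X\cdot\nabla g_{ij}$. Otherwise this term vanishes. Each pair arises from at most two indices. By (3.1), the last sum therefore removes at most half of the preceding one.

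Put $t_i=\sum_jF_{ij}\operatorname{wd}(C_i,e_{ij})$. Using (3.5), $|X|\le\tau\sqrt N$, and $E\tau^2\le C(N\bar\Theta)^{2/d}$, we find
$$E\sum_it_i\le C\,E\big[\tau\sqrt N|s|\big]\le CN\,\bar\Theta^{1/d}D(\nu)^{1/2}. \tag{3.6}$$

*Step 3: the cell of a braced particle.* Let $i$ be braced and put $\|z\|_i=\sum_jF_{ij}|e_{ij}\cdot z|$. For each unit vector $z$ there is a $j$ with $g_{ij}^{-\alpha-2}(e_{ij}\cdot z)^2\ge c\lambda_i$. Since $\lambda_i$ is large, $g_{ij}$ is small, and (U) gives
$$F_{ij}|e_{ij}\cdot z|\ge c\,\lambda_i^{1/2}g_{ij}^{-\alpha/2}\ge c\,\lambda_i^{\gamma}.$$
Hence $\|z\|_i\ge c_\varepsilon\Phi_i^\gamma|z|$ for all $z$. Also $\|z\|_i\ge c\,\Phi_i|e_{ij}\cdot z|$ for the nearest neighbour $j$. The unit ball of this norm thus has volume at most
$$C_\varepsilon\Phi_i^{-1-(d-1)\gamma}=C_\varepsilon\Phi_i^{-(d-1)q}\le C_\varepsilon\Theta_i^{-(d-1)} .$$
Every $z\in C_i-C_i$ satisfies $\|z\|_i\le t_i$. It follows that $w_i\le C_\varepsilon t_i^d\,\Theta_i^{-(d-1)}$, that is, $t_i\ge c_\varepsilon e^{\xi_i/d}\Theta_i$. Inserting this into (3.6) proves the lemma. ∎

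*Proof of Theorem 3.1.* Particles with $g_i=g_0$ have $\Theta_i\le C_\varepsilon$. With $D=D(\nu)$, the two lemmas give
$$\bar\Theta\le C_\varepsilon+CD+C\varepsilon\bar\Theta+C_\varepsilon\bar\Theta^{1/d}D^{1/2}.$$
Choose $\varepsilon$ with $C\varepsilon\le\frac12$ and apply Young's inequality. ∎

From now on $\varepsilon$ and $g_0$ are fixed. Let $\sigma''$ be the part of $\sigma$ that comes from pairs containing a particle with $\Phi_i^{q-1}>L^2$, and let $\sigma'=\sigma-\sigma''$. A ball of radius $\ell\ge1$ contains at most $C\ell^d$ particles. Theorem 3.1 and Jensen's inequality therefore give, for bounded $D(\nu)$ and uniformly in $\ell\ge1$,
$$E_\nu|\sigma''|(\mathbb R^d)\le\frac{CN}{L^2},\qquad E_\nu\int|\sigma'_\ell|^q\,dx\le CN,\qquad E_\nu\Big(\frac{|\sigma'|(\mathbb R^d)}N\Big)^q\le C. \tag{3.7}$$

## 4. Unjamming

This section is deterministic and does not involve $u$. A *packing* is a set $\omega\subset\mathbb R^d$ in which all distances exceed one. For $x\in\omega$ we define $g_x$ as $g_i$ was defined above.

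**Theorem 4.1.** *Let $m>(d-1)/2$, and let $\omega$ be a packing with*
$$\sup_{R\ge1}R^{-d}\sum_{x\in\omega\cap B_R}g_x^{-m}<\infty. \tag{4.1}$$
*Let $\omega'$ be a packing obtained by replacing finitely many points of $\omega$ by equally many others. Then $\omega$ can be deformed continuously into $\omega'$ through packings, moving only finitely many points.*

*Proof.* The packing $\omega'$ also satisfies (4.1). Let $\Gamma=\omega\cup\omega'$. A *bond* is a pair of points that both belong to $\omega$ or both belong to $\omega'$. We move $\Gamma$ so that all bonds stay longer than one. This deforms both packings at once and keeps their common points common.

*Elementary moves.* Let $v$ be a monotone map on $\Gamma$ with $|v|\le\tau$. Let $\chi$ be a cutoff with values in $[0,1]$ and Lipschitz constant $1/h$. Then
$$\big(\chi(x)v(x)-\chi(y)v(y)\big)\cdot(x-y)\ge-\frac\tau h|x-y|^2 .$$
During the motion $x\mapsto x+t\chi(x)v(x)$, $0\le t\le1$, every distance therefore stays above $1-\tau/h$ times its initial value. Distances between points with $\chi=1$ do not decrease.

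*Doubling the gaps.* Put $\delta=\big(m-\frac{d-1}2\big)/(2d)>0$. We choose $\eta_*$ small and then $R$ large. By (4.1), bonds that meet $B_R$ have gaps at least $cR^{-d/m}$. Take $k_*=O(\log R)$ such that $\eta_0=2^{-k_*}\eta_*$ is below this value, and put
$$\eta_k=2^k\eta_0,\qquad h_k=R\eta_k^\delta,\qquad R_0=R,\qquad R_{k+1}=R_k-2h_k-2 .$$
Then $R_{k_*}\ge R/2$. We construct $k_*$ moves such that the following holds after $k$ of them:

> Every point now in $B_{R_k}$ started in $B_R$. Every bond now in $B_{R_k}$ has gap at least $\eta_k$ and is no shorter than it was initially.

This holds for $k=0$. Assume it for $k$, and call a bond in $B_{R_k}$ *tight* if its gap is less than $2\eta_k$. By (4.1), the tight bonds have at most $C\eta_k^mR^d$ endpoints. Apply Lemma 2.2 to these endpoints, with equal weights $C_1\eta_k^{(d+1)/2}$. The ball $B$ has radius
$$\tau_k\le CR\,\eta_k^{(m+(d+1)/2)/d}=CR\,\eta_k^{1+2\delta}.$$

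We choose values $v(x)\in C_x$ at the endpoints one after another, so that every tight bond satisfies
$$|x+v(x)-y-v(y)|\ge1+2\eta_k. \tag{4.2}$$
Suppose that $v(y)$ has been chosen. By (2.4), the vector in (4.2) has component larger than one in the direction of $x-y$. If (4.2) fails, this vector lies in a spherical cap of height $2\eta_k$, whose volume is at most $C\eta_k^{(d+1)/2}$. Each point belongs to a bounded number of tight bonds. A suitable $v(x)$ therefore exists if $C_1$ is a large dimensional constant.

At all other points of $\Gamma$ choose any $v(x)\in\partial\phi(x)$. Then $v$ is monotone and bounded by $\tau_k$. Perform the elementary move with $h=h_k$, with $\chi=1$ on $B_{R_k-h_k-2}$, and with $\chi=0$ outside $B_{R_k-2}$. For small $\eta_*$ we have $\tau_k/h_k\le\eta_k/4$.

Bonds of length at least two remain longer than one. A shorter bond with a moving endpoint lies in $B_{R_k}$, so its length stays above $(1+\eta_k)(1-\eta_k/4)>1$. A point that ends in $B_{R_{k+1}}$ started this move where $\chi=1$, because $\tau_k\le h_k$. By (4.2) and monotonicity, the assertion holds for $k+1$.

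*Opening the centre.* All bonds in $B_{R/2}$ now have gap at least $\eta_*$, and no point has moved further than $CR\eta_*^{1+2\delta}$. Put $\varrho=\eta_*R/200$. For small $\eta_*$ and large $R$, the points that came from $\omega\triangle\omega'$ lie in $B_{\varrho/2}$.

Perform one more move, with $v$ equal to nine times the projection onto $\overline B_\varrho$. Take $h=R/5$, $\chi=1$ on $B_{R/4}$, and $\chi=0$ outside $B_{R/2-2}$. This move is allowed because $9\varrho/h<\eta_*/4$. It dilates $B_\varrho$ by the factor ten and sends all other points outside $B_{10\varrho}$.

*Rearranging.* In $B_{10\varrho}$ both packings are now $10$-separated. Each has the same number $n$ of points not shared with the other, and these lie in $B_{5\varrho}$. For large $R$ we can choose $n$ sites in $B_{5\varrho}$ at distance at least three from each other and from $\Gamma$.

In either packing, move the $n$ points to these sites one at a time. Each follows a straight line, with a detour along the sphere of radius $5/4$ around any point in its way. Both packings arrive at the same configuration. Following one deformation and then the reverse of the other proves the theorem. ∎

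## 5. Local equilibrium

Let $\mathfrak X$ be the compact space of subsets of $\mathbb R^d$ with all distances at least one, with the vague topology. Consider a probability measure $\mu$ on $\mathfrak X$ that is concentrated on packings. For an open cube $\Lambda$, condition $\mu$ on the configuration outside $\Lambda$ and on the number of points inside.

We call $\mu$ *locally Gibbs* if, for every $\Lambda$, this conditional law has density $c_\Lambda e^{-H_\Lambda}$, where $c_\Lambda$ is locally constant on the open set of allowed positions. Here $H_\Lambda$ includes the interaction with the outside. If $c_\Lambda$ is constant, $\mu$ is *canonical Gibbs*.

**Theorem 5.1.** *Let $\mu$ be translation invariant and locally Gibbs, with $E_\mu\sum_{x\in\omega\cap B_1}\Phi_x^q<\infty$. Then $\mu$ is canonical Gibbs. The spatial averages $\varrho$ of $\mathsf n$ and $\bar\sigma$ of $\sigma$ satisfy, almost surely,*
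$$\varrho<\rho_c\qquad\text{and}\qquad\bar\sigma=P(\varrho)\,\mathrm{Id}.$$

*Proof.* Put $m=(\alpha+1)q$. Then $m>d-2\ge(d-1)/2\ge1$, and $\Phi_x^q=g_x^{-m}$. By the ergodic theorem the spatial averages exist and (4.1) holds almost surely. The points with gap below $\eta$ have density $O(\eta^m)=o(\eta)$, so (2.1) gives $\varrho<\rho_c$.

*The Gibbs property.* Let $\Lambda\subset\Lambda'$ be cubes. By consistency of conditional laws, $c_\Lambda$ and $c_{\Lambda'}$ are almost surely proportional as functions of the positions in $\Lambda$. By Theorem 4.1, any two allowed configurations in $\Lambda$ are joined by a path in a sufficiently large $\Lambda'$. Along this path $c_{\Lambda'}$ is constant. Hence $c_\Lambda$ is constant.

*The stress.* We use the classical scaling argument for the virial theorem, after deleting the particles that a small compression would bring into contact. On $\{\varrho=0\}$ the configuration is almost surely empty and there is nothing to prove.

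Fix $M,\delta>0$ and a symmetric matrix $A$. For a configuration of $n=r|\Lambda|$ points in $\Lambda$, let $\sigma_\Lambda$ be the total mass of its own stress measure. Let $\mathcal E$ be the event that
$$\tfrac1M\le r\le\rho_c-\tfrac1M,\qquad\sum_i\Phi_i^q\le M|\Lambda|,\qquad\sigma_\Lambda:A\ge\big(P(r)\operatorname{tr}A+\delta\big)|\Lambda| .$$
It suffices to show that $\mu(\mathcal E)\to0$ as $\Lambda\uparrow\mathbb R^d$. Indeed, this gives $\bar\sigma:A\le P(\varrho)\operatorname{tr}A$ almost surely, which we apply to $\pm A$.

Let $\Lambda^-$ be $\Lambda$ shrunk by the range of $u$. Since $u\ge0$, the conditional probability of $\mathcal E$, given $n$ and the outside, is at most
$$\frac1{Z(\Lambda^-,n)}\cdot\frac1{n!}\int_{\mathcal E}e^{-H}dx. \tag{5.1}$$
Let $t>0$ be small, let $\mathsf T=\mathrm{Id}+tA$, and let $\eta=t^{a}$ with $1/m<a<1$. Below, $o(t)$ is uniform in $\Lambda$ and $r$.

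Delete from $x\in\mathcal E$ the particles with $g_i<\eta$, and call the remaining configuration $x'$. The number deleted is $k\le M\eta^m|\Lambda|$. The stress lost is at most $CM\eta^{(\alpha+1)(q-1)}|\Lambda|$. All gaps of $x'$ are at least $\eta\gg t$, so we may expand $H(\mathsf Tx')$ in $t$. By (U) the remainder is at most $C(t^2/\eta)\sum_i\Phi_i=o(t)|\Lambda|$. Hence
$$H(x)\ge H(x')\ge H(\mathsf Tx')+t\,(\sigma_\Lambda:A-n\operatorname{tr}A)-o(t)|\Lambda| .$$
The change of variables $x'\mapsto\mathsf Tx'$ produces the factor $\exp(-tn\operatorname{tr}A+o(t)|\Lambda|)$. Summing over the deleted set gives
$$\frac1{n!}\int_{\mathcal E}e^{-H}\le e^{-(tP(r)\operatorname{tr}A+t\delta-o(t))|\Lambda|}\sum_{k\le M\eta^m|\Lambda|}\frac{|\Lambda|^k}{k!}\,Z(\mathsf T\Lambda,n-k).$$

Because $am>1$, we have $\sum_k|\Lambda|^k/k!\le e^{o(t)|\Lambda|}$ and $k=o(t)|\Lambda|$. Since $f$ is $C^1$,
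$$\lim_{\Lambda\uparrow\mathbb R^d}\frac{\log Z(\mathsf T\Lambda,n-k)}{|\Lambda|}=-\det\mathsf T\;f\Big(\frac{r-o(t)}{\det\mathsf T}\Big)=-f(r)+tP(r)\operatorname{tr}A+o(t),$$
uniformly for the values of $r$ and $k$ under consideration. Thus (5.1) is at most $\exp\big(-(t\delta-o(t))|\Lambda|+o(|\Lambda|)\big)$. For small fixed $t$ this tends to zero. ∎

## 6. Identification of the stress

### 6.1. The static estimate

**Proposition 6.1.** *Let $\nu_N$ be regular with $\sup_ND(\nu_N)<\infty$. Let $0\le\varphi\in C_c^\infty(\mathbb R^d)$ and $r\in[0,\rho_c)$. Then*
$$\lim_N\frac1NE\int\varphi_L\,d(\sigma-\mathsf p\,\mathrm{Id})=0, \tag{6.1}$$
*and for $0<\delta<1$, with $C$ independent of $\delta$,*
$$\liminf_N\frac1NE\int\varphi_L\,(\mathsf n_{\delta L}-r)\,\big(d\mathsf p-P(r)\,dx\big)\ge-C\delta. \tag{6.2}$$

*Proof.* It suffices to argue along subsequences.

*Step 1: the local limit.* Let $B_R$ contain the support of $\varphi$. Let $\mu_N$ be the law of the configuration seen from a uniformly distributed point of $B_{RL}$. Along a subsequence $\mu_N$ converges to a translation-invariant $\mu$ on $\mathfrak X$. By Theorem 3.1 and Fatou's lemma, $\mu$ satisfies the moment condition of Theorem 5.1. In particular it is concentrated on packings.

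We show that $\mu$ is locally Gibbs. Fix $\Lambda$ and $n$. Let $\theta=\theta_1(x_1,\dots,x_n)\,\theta_2(\omega\setminus\Lambda)$, with $\theta_1\in C_c^1(\Lambda^n)$ and $\theta_2$ continuous. We assume that on the support of $\theta$ the gaps of $x_1,\dots,x_n$ are bounded below. For a coordinate derivative $\partial$ in $x_1$, let
$$\mathcal R(\omega)=\mathbf 1_{\{|\omega\cap\Lambda|=n\}}\sum_{\text{labellings of }\omega\cap\Lambda}\big(\theta\,\partial H_\Lambda-\partial\theta\big).$$
The average of the translates of $\mathcal R$ over $B_{RL}$ has the form $X\cdot\nabla H-\operatorname{div}X$, with $|X_i|\le C/N$. By (2.3), $|E_{\mu_N}\mathcal R|\le C/L$.

The function $\mathcal R$ is bounded, and it is continuous unless $\omega$ meets $\partial\Lambda$, which is a $\mu$-null event. Hence $E_\mu\mathcal R=0$. Using countably many $\theta$, we find that almost surely $e^{H_\Lambda}$ times the conditional law has zero distributional gradient on the set of allowed positions. This is the locally Gibbs property.

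*Step 2: one block.* By Theorem 5.1 and the mean ergodic theorem, $\mathsf n_\ell(0)\to\varrho$ and $\sigma_\ell(0)\to P(\varrho)\mathrm{Id}$ in $L^1(\mu)$ as $\ell\to\infty$. For fixed $\ell$ these variables are uniformly integrable under $\mu_N$, by (3.7). Since $P$ is non-decreasing, we conclude that
$$\lim_{\ell\to\infty}\limsup_N\frac1NE\int\varphi_L\Big(|\sigma_\ell-\mathsf p_\ell\mathrm{Id}|+\big[(\mathsf p_\ell-P(r))(\mathsf n_\ell-r)\big]_-\Big)dx=0. \tag{6.3}$$
Convolution with $\vartheta_\ell$ changes the expressions in (6.1) and (6.2) by $O(\ell/(\delta L))$. In particular (6.1) follows.

*Step 3: two blocks.* As in [V], we test the balance of forces with a Green function. Let
$$\mathsf K=\nabla\Delta^{-1}(\vartheta_\ell-\vartheta_{\delta L}),\qquad\zeta=\mathsf K*\mathsf n,$$
so that $\operatorname{div}\zeta=\mathsf n_\ell-\mathsf n_{\delta L}$. By Newton's theorem $\mathsf K$ is supported in $B_{\delta L}$. Moreover $|\mathsf K|\le C(\ell+|x|)^{1-d}$ and $|\nabla\mathsf K|\le C(\ell+|x|)^{-d}$. The hard core and the Calderón–Zygmund inequality give, with $q'=q/(q-1)$,
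$$|\zeta|\le C\delta L,\qquad|\nabla\zeta|\le C\log L,\qquad\int|\nabla\zeta|^{2q'}dx\le CN. \tag{6.4}$$

Apply (2.3) with $X_i=\big(\vartheta_\ell*(\varphi_L\zeta)\big)(x_i)$. The dependence of $\zeta$ on $x_i$ contributes $O(N\ell^{-d})$ to $\operatorname{div}X$. The right-hand side of (2.3) is $O(\delta N)$, and so is the expected term containing $\nabla\varphi_L$. By (2.2),
$$\frac1N\Big|E\int\varphi_L\,\sigma_\ell:\nabla\zeta\,dx\Big|\le C(\delta+\ell^{-d}).$$
For $M\ge1$, Hölder's inequality together with (3.7) and (6.4) gives
$$\frac1NE\int|\sigma_\ell||\nabla\zeta|\,\mathbf 1_{\{|\nabla\zeta|>M\}}\le\frac CM+\frac{C\log L}{L^2}.$$
On $\{|\nabla\zeta|\le M\}$ we may replace $\sigma_\ell$ by $\mathsf p_\ell\mathrm{Id}$, by (6.3). Letting $M\to\infty$ last, we obtain
$$\limsup_{\ell\to\infty}\limsup_N\frac1N\Big|E\int\varphi_L\,\mathsf p_\ell\,(\mathsf n_\ell-\mathsf n_{\delta L})\Big|\le C\delta .$$
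Also $\int\varphi_L(\mathsf n_\ell-\mathsf n_{\delta L})=O(\delta N)$. Combining these two bounds with (6.3) gives (6.2). ∎

### 6.2. The dynamic estimate

Let $S_N(t)$ be the image of $\sigma/N$ under $x\mapsto x/L$, evaluated at the configuration $LY(t)$.

**Proposition 6.2.** *Along a subsequence, let $\mathbb Q_N$ be laws on paths with $\mathbb Q_N\le e^{MN}\mathbb P_N$. Suppose that $\rho_N$ converges in $\mathbb Q_N$-probability to a deterministic $\rho\in\mathcal C$. Then $\rho$ is admissible, and $E_{\mathbb Q_N}S_N(t,dy)\,dt$ converges vaguely on $[0,T]\times\mathbb R^d$ to $P(\rho)\,\mathrm{Id}\,dy\,dt$.*

*Proof.* The hard core gives $\rho_t\le\rho_c$. For $t_1<t_2$, let $h\pi_N$ be the marginal of $\mathbb Q_N$ averaged over $[t_1,t_2]$. For bounded $\Psi$, Jensen's inequality and the Feynman–Kac formula give
$$\int\Psi h\,d\pi_N\le\frac{MN}{t_2-t_1}+\sup_{\|\psi\|_{L^2(\pi_N)}=1}\int\Big(\Psi\psi^2-\tfrac12|\nabla\psi|^2\Big)d\pi_N .$$
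By the Donsker–Varadhan duality [DV], $\sqrt h$ belongs to the domain of the Dirichlet form, and
$$\tfrac12\int|\nabla_y\sqrt h|^2d\pi_N\le\frac{MN}{t_2-t_1}.$$
Since $\nabla V$ is bounded, in microscopic variables this says that $D$ is bounded uniformly in $N$.

For fixed $N$, the bounded function $\sqrt h$ is a limit in the form norm of uniformly bounded functions in $C_c^\infty$. Also $\sum_i\Phi_i\in L^2(\pi_N)$. Hence (3.7) and Proposition 6.1 extend to the averaged marginals.

By (3.7) and (6.1), every vague limit point of $E\,S_N\,dt$ has the form $\Pi\,\mathrm{Id}\,dy\,dt$ with $0\le\Pi\in L^1\cap L^q$. The function $\mathsf n_{\delta L}(Ly)$ is bounded, and converges in probability, uniformly in $(t,y)$, to $\rho_t*\vartheta_\delta(y)$. The total mass of $S_N$ is uniformly integrable by (3.7). Thus (6.2) gives
$$\int_{t_1}^{t_2}\!\!\int\varphi\,(\rho*\vartheta_\delta-r)\big(\Pi-P(r)\big)\,dy\,dt\ge-C\delta .$$

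Letting $\delta\to0$, we find that almost everywhere $(\rho-r)(\Pi-P(r))\ge0$ for all rational $r\in[0,\rho_c)$. Recall that $P$ is continuous, with $P(0)=0$ and $P(\rho_c-)=\infty$. Letting $r\to\rho$ from either side (Minty's argument) shows that $\rho<\rho_c$ and $\Pi=P(\rho)$ almost everywhere. ∎

## 7. Proofs of Theorems 1.3 and 1.4

### 7.1. Martingales and exponential tightness

For $\varphi\in C_c^\infty([0,T]\times\mathbb R^d)$ put
$$\mathcal M^\varphi(\rho,S)=\langle\rho_T,\varphi_T\rangle-\langle\rho_0,\varphi_0\rangle-\int_0^T\Big[\langle\rho_t,\partial_t\varphi-\nabla V\cdot\nabla\varphi\rangle+\tfrac12\langle S_t,\nabla^2\varphi\rangle\Big]dt .$$
Write $\mathcal M_N^\varphi=\mathcal M^\varphi(\rho_N,S_N)$, and $\mathcal M^\varphi(\rho)=\mathcal M^\varphi(\rho,P(\rho)\mathrm{Id})$ for admissible $\rho$. By Itô's formula and (2.2), under $\mathbb P_N$,
$$\mathcal M_N^\varphi=\frac1N\sum_i\int_0^T\nabla\varphi(t,Y_i)\cdot dB_i. \tag{7.1}$$

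Proposition 6.2 has the following consequence. Given $\rho\in\mathcal C$, $\varphi$, and $\delta,M>0$, there is a neighbourhood $O$ of $\rho$ such that, for large $N$,
$$\mathbb P_N\big(\rho_N\in O,\ |\mathcal M_N^\varphi-\mathcal M^\varphi(\rho)|>\delta\big)\le e^{-MN}. \tag{7.2}$$
If $\rho$ is not admissible, (7.2) holds with the second condition omitted. Indeed, suppose that (7.2) fails. Take shrinking neighbourhoods along a subsequence, fix the sign of the deviation, and condition $\mathbb P_N$ on the resulting events. The conditioned laws contradict Proposition 6.2.

The laws of $\rho_N$ under $\mathbb P_N$ are exponentially tight. To see this, subtract (1.1) from its time reversal, as in [LZ]:
$$2\big(Y(t)-Y(t')\big)=B(t)-B(t')+\hat B(T-t)-\hat B(T-t'),$$
where $\hat B$ is another standard Brownian motion in $\mathbb R^{dN}$. By the Cauchy–Schwarz inequality, the $\frac14$-Hölder seminorms satisfy $E\exp\sum_i[Y_i]_{1/4}\le e^{CN}$. Together with Lemma 2.1, this bounds the first moment of $\rho_N(0)$ and the Hölder norm of $\rho_N$ in the $1$-Wasserstein distance, with exponential tails. Such bounds define compact subsets of $\mathcal C$.

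### 7.2. Uniqueness

**Lemma 7.1.** *Two solutions of (1.3) with the same initial datum coincide.*

*Proof.* Let $\rho,\rho'$ be the solutions, and put $z=\rho-\rho'$ and $\psi=G*z$. Since $z\in L^1\cap L^\infty$, we have $\nabla\psi\in H^1\cap L^\infty$. Put $a=b-\nabla V-\beta\nabla G*\rho$.

Mollify the equation for $z$ in space and test it with the mollified $\psi$. The mollification can be removed by dominated convergence, because $P(\rho),P(\rho')\in L^1$. For $\mathcal Y=\|\nabla\psi\|_2^2$ we obtain
$$\tfrac12\dot{\mathcal Y}=-\tfrac12\int\big(P(\rho)-P(\rho')\big)z+\int\nabla a:\Big(\nabla\psi\otimes\nabla\psi-\tfrac12|\nabla\psi|^2\mathrm{Id}\Big)-\beta\int\rho'|\nabla\psi|^2 .$$
The first term on the right is non-positive. For $p\ge2$ we have $\|\nabla^2G*\rho\|_p\le Cp$, and hence $\dot{\mathcal Y}\le C\mathcal Y+Cp\,\mathcal Y^{1-1/p}$. As in Yudovich's argument, the choice $p=\log(1/\mathcal Y)$ and Osgood's lemma give $\mathcal Y\equiv0$. ∎

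### 7.3. Proof of Theorem 1.3

Let $\mathbb Q_N$ be the law of the process. The drift (1.2) is bounded, so Girsanov's theorem gives $\mathcal H(\mathbb Q_N|\mathbb P_N)\le CN$. By the entropy inequality,
$$\mathbb P_N(\mathcal E)\le e^{-MN}\quad\Longrightarrow\quad\mathbb Q_N(\mathcal E)\le C/M. \tag{7.3}$$
Hence the laws of $\rho_N$ are tight. Let $\mathbb Q$ be a limit point, and let $\mathcal K\subset\mathcal C$ be a compact set that contains no solution of (1.3).

Fix $M$. Each $\rho\in\mathcal K$ is either not admissible, or violates the weak form of (1.3) for some test function $\varphi$. Consider the second case. Under $\mathbb Q_N$, the quantity $\mathcal M_N^\varphi$ equals the contribution of (1.2) plus a martingale term of variance $O(1/N)$. For large $N$ and $\rho_N$ close to $\rho$, the contribution of (1.2) is close to
$$\iint\rho\,(b-\beta\nabla G*\rho)\cdot\nabla\varphi .$$
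Here we use that, by the hard core, pairs at distance less than $\eta$ contribute $O(\eta)$.

In both cases, therefore, $\rho$ has a neighbourhood $O$ such that $\{\rho_N\in O\}$ is contained in the event of (7.2), up to a set of vanishing $\mathbb Q_N$-probability. Cover $\mathcal K$ by finitely many such neighbourhoods and apply (7.3) to the union of these events. This gives $\mathbb Q(\mathcal K)\le C/M$, and so $\mathbb Q(\mathcal K)=0$.

The measure $\mathbb Q$ is concentrated on paths starting at $\rho^\circ$. By Lemma 7.1, at most one of these is a solution. By inner regularity, a solution exists and $\mathbb Q$ is the point mass on it.

Finally, let $\mathcal F(\rho^\circ)<\infty$. By Lemma 2.1, conditioning $\pi_N$ on slowly shrinking neighbourhoods of $\rho^\circ$ gives initial laws with
$$\mathcal H(\nu_N|\pi_N)\le N\big(2\mathcal F(\rho^\circ)+o(1)\big). \tag{7.4}$$
This completes the proof. ∎

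### 7.4. Characterization of the rate function

For an admissible path put
$$J(\rho)=\sup_\varphi\Big\{\mathcal M^\varphi(\rho)-\tfrac12\iint|\nabla\varphi|^2\rho\Big\}.$$
Thus $J(\rho)=0$ exactly when $\rho$ solves (1.3) with $b=0$ and $\beta=0$. Write $\hat\rho_t=\rho_{T-t}$.

**Lemma 7.2.** *Let $\rho$ be admissible, with $\mathcal F(\rho_0)$ and $\mathcal F(\rho_T)$ finite. Then $I(\rho)<\infty$ if and only if $J(\rho)+J(\hat\rho)<\infty$. In that case*
$$I(\rho)=2\mathcal F(\rho_0)+J(\rho)=2\mathcal F(\rho_T)+J(\hat\rho).$$

*Proof.* If $I(\rho)<\infty$, then $J(\rho)$ and $J(\hat\rho)$ are finite by the Cauchy–Schwarz inequality. Conversely, assume that both are finite.

Let $\mathcal T$ be the closure of the gradients of test functions in $L^2(\rho\,dy\,dt)$. Below, norms and inner products refer to this space. By the Riesz representation theorem, applied to $\rho$ and to $\hat\rho$, there are $v,w\in\mathcal T$ with
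$$\partial_t\rho=-\operatorname{div}(\rho v),\qquad\tfrac12\Delta P(\rho)+\operatorname{div}(\rho\nabla V)=\operatorname{div}(\rho w),$$
and
$$J(\rho)=\tfrac12\|v+w\|^2,\qquad J(\hat\rho)=\tfrac12\|v-w\|^2 .$$
Since $v\in\mathcal T$, we have $\|v\|^2=\int|\dot\rho|^2dt$. It remains to show that
$$w=\frac{\nabla P(\rho)}{2\rho}+\nabla V,\qquad\mathcal F(\rho_T)-\mathcal F(\rho_0)=\langle v,w\rangle. \tag{7.5}$$

We know that $P(\rho)\in L^1$ and that $\Delta P(\rho)$ is the divergence of an $L^2$ field. The Fourier transform then gives $\nabla P(\rho)\in L^2$. Let $f_k(0)=0$, and let $f_k'-k$ be the truncation of $f'$ to $[-k,k]$. Because $P=f^*\circ f'$, the function $\varphi_k=f_k'(\rho)$ is a bounded Lipschitz function of $P(\rho)$ that vanishes where $\rho$ is small. Hence $\varphi_k\in L^2(0,T;H^1)$, $\nabla\varphi_k\in\mathcal T$, and
$$\rho\nabla\varphi_k=\mathbf 1_{\{|f'(\rho)|<k\}}\nabla P(\rho).$$

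Testing the equation for $w$ with $\varphi_k$ gives $\|\nabla\varphi_k\|\le2\|w-\nabla V\|$. Therefore $\nabla\varphi_k\to\nabla P(\rho)/\rho$ in $\mathcal T$. Also $\nabla V\in\mathcal T$. The two sides of the first identity in (7.5) now belong to $\mathcal T$ and have the same weighted divergence, so they agree.

We have $\rho\in W^{1,2}(0,T;H^{-1})$, and $\varphi_k\in L^2(0,T;H^1)$ is a subgradient of the convex functional $\int f_k(\rho)$. The chain rule for lower semicontinuous convex functionals on a Hilbert space [Br, Lemme 3.3] gives
$$\int f_k(\rho_T)-\int f_k(\rho_0)=\langle v,\nabla\varphi_k\rangle .$$
The terms $k\int\rho$ cancel, and $f_k(r)-kr\to f(r)$. Dominated convergence applies because finite free energy implies a finite first moment. Adding $\int V\rho_T-\int V\rho_0=\langle v,\nabla V\rangle$ to half of the limit identity proves (7.5). ∎

### 7.5. Proof of Theorem 1.4 and Corollary 1.5

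Let $\rho$ be admissible. By (7.1), the variable
$$\exp\Big(N\mathcal M_N^\varphi-\frac N2\int_0^T\langle\rho_N,|\nabla\varphi|^2\rangle dt\Big)$$
has conditional mean one given the initial configuration. Combine this with (7.2) and Lemma 2.1, and optimize over $\varphi$. We obtain
$$\inf_{O\ni\rho}\limsup_N\tfrac1N\log\mathbb P_N(\rho_N\in O)\le-2\mathcal F(\rho_0)-J(\rho). \tag{7.6}$$
By reversibility, the same expression is also at most $-2\mathcal F(\rho_T)-J(\hat\rho)$. Lemma 7.2 shows that it is at most $-I(\rho)$. For paths that are not admissible it equals $-\infty$, by (7.2). Exponential tightness turns these local bounds into part 1.

For part 2, note that $J(\rho)=\frac12\iint|b|^2\rho$. Let $\mathbb Q_N$ be the law of the process with drift $b$, started from the laws in (7.4) with $\rho^\circ=\rho_0$. By Theorem 1.3, $\mathbb Q_N(\rho_N\in O)\to1$. Girsanov's theorem then gives
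$$\liminf_N\tfrac1N\log\mathbb P_N(\rho_N\in O)\ge-\limsup_N\tfrac1N\mathcal H(\mathbb Q_N|\mathbb P_N)\ge-2\mathcal F(\rho_0)-J(\rho).$$
Comparison with the time-reversed form of (7.6) shows that $\mathcal F(\rho_T)$ and $J(\hat\rho)$ are finite. Lemma 7.2 gives $I(\rho)=2\mathcal F(\rho_0)+J(\rho)$, which proves part 2.

The identity in Corollary 1.5 says that $I(\rho)=2\mathcal F(\rho_0)$. For the limit path this is part 2 with $b=0$. Conversely, by Lemma 7.2 the identity implies $J(\rho)=0$, and Lemma 7.1 gives uniqueness. ∎

## Appendix A. Existence of the particle system

The coefficients of (1.1) are locally Lipschitz on the set of non-overlapping configurations. A unique solution therefore exists up to the first contact or explosion. In microscopic variables, the function $\mathcal W=H+2\sum_iV(x_i/L)$ has compact sublevel sets in $\Omega$, and the generator is a multiple of $\Delta-\nabla\mathcal W\cdot\nabla$.

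Let $F_*=\max F_{ij}$, and consider the connected component of the interaction graph that contains a pair attaining this maximum. Dilating this component about one of its particles shows that $|\nabla H|\ge c_NF_*$, since all forces are repulsive. On the other hand, (U) gives
$$\Delta H\le C_N(1+F_*)^{(\alpha+2)/(\alpha+1)},$$
and the exponent is less than two. Hence $\Delta\mathcal W-|\nabla\mathcal W|^2\le C_N$. So $\mathcal W$ is a Lyapunov function, and neither contact nor explosion occurs.

The process is thus the conservative symmetric diffusion whose Dirichlet form is the closure of $\frac12\int|\nabla\psi|^2d\pi_N$ on smooth compactly supported functions. The bounded drift (1.2) is added by Girsanov's theorem.
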